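\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\osc}{\operatorname{osc}}

\title{Sharp convergence rates to stationarity for closed Brownian networks, and the exponent $3/2$ without product form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast a balanced closed Brownian network, that is, a driftless obliquely reflected Brownian motion in a simplex, converges to stationarity. For every dimension, routing matrix and covariance matrix, the Wasserstein relaxation time is, up to universal constants, the population times the maximal commute time of the routing chain divided by the idleness rate. For a cycle of $d$ stations with population $N$ and arbitrary service variances in a fixed range, the total variation mixing time is of exact order $N^2/\sqrt d$. At fixed density this is the Kardar--Parisi--Zhang time scale $d^{3/2}$. It confirms a conjecture of Jara for a family of systems in which no exact formula, not even for the stationary distribution, is available.
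\end{abstract}

\section{Introduction}

In heavy traffic, the queue lengths of a single-class network are approximated by a reflected Brownian motion (RBM). It lives in an orthant if the network is open \cite{HR}, and in a simplex if the network is closed, so that a fixed population circulates among the stations \cite{HWC,CM2}. The stationary distribution is explicit only for special parameters. It is usually computed by simulation, so one needs to know how the time to equilibrium depends on the parameters and the dimension. In this work we give matching upper and lower bounds on this time for balanced closed networks.

Earlier quantitative results concern open networks. Blanchet and Chen \cite{BC} used synchronous couplings to obtain relaxation times polynomial in the dimension. Banerjee and Budhiraja \cite{BB} proved an explicit upper bound for all stable parameters, and Banerjee and Brown \cite{BBr} obtained local dimension-free rates. In these arguments the discrepancy between two coupled copies is routed out of the network, at a rate governed by the decay of the powers of the routing matrix. Nothing leaves a closed network, and the contraction coefficient $n(R)$ of \cite{BB} is infinite. Two copies approach each other only when discrepancies of opposite signs meet. Theorem \ref{thm1} shows that the strict convexity of the idleness rate in the population forces such meetings, and identifies the Wasserstein relaxation time for every routing and covariance.

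Convergence in total variation can be much slower. A cycle of stations is the same as a system of Brownian particles on a circle with one-sided collisions. With equal variances this is an exactly solvable model in the Kardar--Parisi--Zhang (KPZ) class \cite{WFS}. The time scale $d^{3/2}$ for the totally asymmetric exclusion process on a circle of length $d$ was found by Bethe ansatz in \cite{GS}; see \cite{BL,ACS} for limit theorems on this scale. Schmid and Sly \cite{SS} proved that it is the order of the mixing time, using estimates from integrable probability. They record a conjecture of Jara \cite[Conjecture 1.4]{SS}: up to logarithms, this order should hold for all reasonable conservative systems on the circle whose current has nonzero curvature. We know of no earlier proof for a system whose stationary distribution is not explicit. Theorem \ref{thm2} gives one, with no logarithmic loss, for Brownian cycles with arbitrary unequal variances.

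One of our tools is an identity that expresses covariances through the points where geodesics separate. The cancellation behind it was found by Gu and Quastel \cite{GQ} for the KPZ equation. Versions for Brownian last passage percolation with equal variances and for the directed landscape are in \cite{RSZZ,GQX}, and a related formula for a single queue is in \cite{WY}. With unequal variances the identity no longer identifies the stationary law, but we show that it still gives two-sided estimates. Deducing mixing from coalescence of geodesics on a cylinder follows \cite{SS}. The way we produce coalescence is different.

\section{Model, notation and assumptions}

Let $d\ge2$ and $S_N=\{x\in\R^d_+:\sum_ix_i=N\}$ for $N>0$. We assume the following.
\begin{itemize}
\item[(A1)] The routing matrix $P$ is stochastic and irreducible, with zero diagonal.
\item[(A2)] The covariance matrix $\Sigma$ has rank $d-1$, and $\Sigma\one=0$.
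\end{itemize}
Let $\pi$ be the invariant probability vector of $P$ and put $R=(I-P^T)\operatorname{diag}(\pi)$. The factor $\operatorname{diag}(\pi)$ only fixes the units of local time. It makes $R\one=R^T\one=0$. For a driftless Brownian motion $W$ with covariance $\Sigma$, the network started at $x\in S_N$ is
\begin{equation}\label{rbm}
X(t;x)=x+W(t)+RL(t;x)\in S_N ,
\end{equation}
where $L$ is continuous and nondecreasing, $L(0)=0$, and $L_i$ increases only when $X_i=0$. The absence of drift means that the network is balanced: all stations have the same relative load. All copies, of all populations, are driven by the same $W$.

We use three standard facts.
\begin{itemize}
\item[(S1)] Equation \eqref{rbm} has a pathwise unique solution. The process $L$ is the least nonnegative nondecreasing function that keeps the right side nonnegative, and it is integrable. The process $X$ is strong Markov, with a unique stationary distribution $\nu$ on $S_N$ \cite{HWC,CM1}.
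\item[(S2)] If $x\le y$, then $X(t;x)\le X(t;y)$.
\item[(S3)] A station holding mass $a$ cannot empty before $W$ has moved by $a/C(P)$.
\end{itemize}
For (S2) and (S3), note that while one station is nonempty the others form an open network. The reflection map of an open network is Lipschitz \cite{HR}, and raising its initial state raises $X$ and lowers $L$ \cite{KW}. Comparing with the copy started at $x\vee y$ and using conservation of mass shows that $\|X(t;x)-X(t;y)\|_1$ is nonincreasing.

In stationarity $R\,\E L(t)=0$, so $\E L(t)=\ell(N)t\one$ for some $\ell(N)>0$. We call $\ell(N)$ the \emph{idleness rate}. Brownian scaling gives
\begin{equation}\label{scal}
\ell(N)=\ell(1)/N .
\end{equation}
Let $\hh=\max_{i,j}(\E_i\tau_j+\E_j\tau_i)$ be the maximal commute time of the discrete-time chain $P$. We write $\osc$ for maximum minus minimum, $W_1$ for the Wasserstein distance associated with $\|\cdot\|_1$, and $\mathcal L$ for the law of a random variable.

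\section{Main results}

The simplex $S_N$ has diameter $2N$. Define
\[
t_{rel}=\inf\Big\{t:\sup_{x\in S_N}W_1(\mathcal L(X(t;x)),\nu)\le N/4\Big\},\qquad \TT=\frac{N\hh}{\ell(N)} .
\]

\begin{theorem}\label{thm1}
Under (A1) and (A2), for all $N>0$, $x,y\in S_N$ and $t>0$,
\[
\E\|X(t;x)-X(t;y)\|_1\le 56\,N\,\TT/t .
\]
Moreover, $\TT/64\le t_{rel}\le224\,\TT$.
\end{theorem}

The \emph{cyclic network} has stations $k\in\Z_d$, and station $k$ feeds station $k+1$. After a change of units for $L$, it is
\begin{equation}\label{cyc}
X_k(t)=x_k+\beta_k(t)-\beta_{k-1}(t)+L_k(t)-L_{k-1}(t),\qquad \beta_k=\sigma_kB_k,
\end{equation}
with independent standard Brownian motions $B_k$. For $d\ge3$, the skew-symmetry condition for a product form \cite{HWC} holds only if all the $\sigma_k$ are equal. Let $\tau_{c}$ be the first time at which all the copies $X(\cdot;x)$, $x\in S_N$, coincide, and let
\[
t_{mix}(\varepsilon)=\inf\Big\{t:\sup_x\|\mathcal L(X(t;x))-\nu\|_{TV}\le\varepsilon\Big\}.
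\]

\begin{theorem}\label{thm2}
Fix $\kappa\ge1$. There is $c=c(\kappa)>0$ such that, for all $d\ge2$, $N>0$, $t\ge0$ and $\sigma_k^2\in[1,\kappa]$,
\[
\sup_x\|\mathcal L(X(t;x))-\nu\|_{TV}\le\PP(\tau_c>t)\le2\exp\big(-c\,t\sqrt d/N^2\big).
\]
For each $\varepsilon\in(0,1)$ there are positive constants $c',C',d_0$, depending only on $\kappa$ and $\varepsilon$, such that for $d\ge d_0$,
\[
c'\,\frac{N^2}{\sqrt d}\le t_{mix}(\varepsilon)\le C'\,\frac{N^2}{\sqrt d}.
\]
\end{theorem}

\begin{rem}
The variances need not be periodic, random, or close to one another. We do not treat networks with drift, and we do not decide whether cutoff occurs.
\end{rem}

\section{Outline of approach}

\begin{itemize}
\item[(i)] If the discrepancies between two copies never met, the maximum and minimum of the copies would solve \eqref{rbm} with populations $N\pm q$, and would have the same total idleness as the two copies. This contradicts the strict convexity of \eqref{scal}. Section \ref{sec:ann} makes this quantitative and proves Theorem \ref{thm1}. The argument is in the spirit of Glimm's interaction estimate for conservation laws \cite{Gl}.
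\item[(ii)] Section \ref{sec:lpp} writes the cyclic network as last passage percolation on a cylinder. It shows that at time $t$ all height profiles agree, up to additive constants, within order $d^2/t$.
\item[(iii)] Section \ref{sec:ibp} proves the integration by parts formula. It implies that stationary heights fluctuate on the scale $\sqrt d$ over times of order $d$. This scale equals $d^2/t$ when $t=d^{3/2}$.
\item[(iv)] Section \ref{sec:peak} produces two events of probability bounded below. On the first, a peak in the height profile attracts all geodesics into a short arc. On the second, all geodesics between two short segments share a point.
\item[(v)] Section \ref{sec:main} combines these events to obtain coalescence. The lower bound comes from the fact that geodesics wind around the cylinder a whole number of times.
\end{itemize}
We first make the scale $\TT$ explicit in two settings.

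\section{Examples}

\subsection{Closed generalized Jackson networks}
Suppose that station $k$ serves at rate $\pi_k$, with squared coefficient of variation $c_k^2$. Let $P_k$ be the $k$-th row of $P$, written as a column. The Brownian model has
\[
\Sigma=\sum_k\pi_k\big[c_k^2(e_k-P_k)(e_k-P_k)^T+\operatorname{diag}(P_k)-P_kP_k^T\big].
\]
If all $c_k=1$, then $\Sigma=R+R^T$. Skew-symmetry holds and $\nu$ is uniform \cite{HWC}, so $X_i$ has density $(d-1)/N$ at zero. Its semimartingale local time at zero is $2\pi_iL_i$, and $\Sigma_{ii}=2\pi_i$. Hence $\ell(N)=(d-1)/N$.

By minimality, $L$ is a convex function of the path $W$. Jensen's inequality then shows that $\ell$ is increasing in $\Sigma$ for the order of quadratic forms. It is also homogeneous of degree one in $\Sigma$. So if $c_k^2\in[\kappa^{-1},\kappa]$ for all $k$, then for every routing matrix
\[
\frac1{64\kappa}\,\frac{N^2\hh}{d-1}\le t_{rel}\le224\,\kappa\,\frac{N^2\hh}{d-1}.
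\]
When $P$ is doubly stochastic and time is rescaled so that each station serves at rate one, $t_{rel}$ is of order $(N/d)^2\hh$. The cycle \eqref{cyc} has $\hh=d$. Its total variation mixing time therefore exceeds $t_{rel}$ by a factor of order $\sqrt d$.

\subsection{Reversible routing}
If $P$ is reversible, then $R$ is symmetric. Let $R^+$ be its pseudo-inverse. It\^o's formula for $\frac12X^TR^+X$ in stationarity gives $N\ell(N)=\frac12\operatorname{Tr}(R^+\Sigma)$. Thus $\TT=2N^2\hh/\operatorname{Tr}(R^+\Sigma)$ for every covariance matrix.

\section{Annihilation of discrepancies}\label{sec:ann}

\begin{lemma}\label{pot}
If $Rg=z$ or $R^Tg=z$, then $\osc g\le\frac12\hh\|z\|_1$. For some $i,j$, a solution of $R^Tg=e_i-e_j$ has $g_i-g_j=\hh$.
\end{lemma}
\begin{proof}
We have $R^T=\operatorname{diag}(\pi)(I-P)$. A solution of $R^Tg=e_i-e_j$ is given by $g_k=\pi_i^{-1}\E_k[\text{number of visits to $i$ before }\tau_j]$. It satisfies $0=g_j\le g\le g_i=\E_i\tau_j+\E_j\tau_i$. Any $z\perp\one$ is a positive combination of vectors $e_i-e_j$ with total weight $\frac12\|z\|_1$. For $R$, use the time-reversed chain, which has the same commute times.
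\end{proof}

Let $x,y\in S_N$, and solve $Rg=x-y$ with $\min g=0$. Then $L(\cdot;x)+g$ is feasible for the initial state $y$. By (S1) and symmetry,
\begin{equation}\label{Llip}
|L_i(t;x)-L_i(t;y)|\le\tfrac12\hh\|x-y\|_1,\qquad |\E L_i(t;x)-\ell(N)t|\le N\hh .
\end{equation}

\begin{lemma}\label{corr}
There is a function $V$ on $\R^d_+\setminus\{0\}$, $2\hh$-Lipschitz for $\|\cdot\|_1$, such that $L_1(t;x)+V(X(t;x))-\ell(\|x\|_1)t$ is a martingale for every $x$.
\end{lemma}
\begin{proof}
On $S_1$ put $\phi_t(x)=\E L_1(t;x)-\ell(1)t$. Then $\phi_{s+t}(x)=\phi_s(x)+\E\phi_t(X(s;x))$. By \eqref{Llip}, these functions are $\hh/2$-Lipschitz and bounded by $\hh$. Let $V$ be a subsequential uniform limit of $n^{-1}\int_0^n\phi_t\,dt$. It obeys the same bounds, and $V(x)=\phi_s(x)+\E V(X(s;x))$, which is the martingale property. Extend $V$ by $V(Nx)=NV(x)$. Brownian scaling preserves the martingale property. If $\|x\|_1\le\|y\|_1$, passing through the point $y\|x\|_1/\|y\|_1$ gives $|V(x)-V(y)|\le2\hh\|x-y\|_1$.
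\end{proof}

\begin{lemma}\label{inter}
Let $x,y\in S_N$ and $q(t)=\frac12\|X(t;x)-X(t;y)\|_1$. If $q(0)\le N/2$, then
\[
\E\int_0^\infty q(t)^2\,dt\le7N\TT q(0).
\]
\end{lemma}
\begin{proof}
Write $q=q(0)$. Run four copies $X^x,X^y,X^\vee,X^\wedge$ from $x$, $y$, $x\vee y$ and $x\wedge y$. The last two have populations $N+q$ and $N-q$. Choose a station $o$ with $(x\wedge y)_o\ge N/(2d)$. Let $\theta$ be the minimum of $1$ and the first time at which $X_o^\wedge=0$, and put $a=q-q(\theta)\ge0$. By (S2) and conservation of mass, at time $\theta$,
\begin{equation}\label{aa}
\|X^\vee-X^x\vee X^y\|_1=a=\|X^x\wedge X^y-X^\wedge\|_1 .
\end{equation}
Let $\Delta=(L^\vee+L^\wedge-L^x-L^y)(\theta)$. Then $R\Delta=(X^\vee+X^\wedge-X^x-X^y)(\theta)$ has norm at most $2a$. Station $o$ has not idled in any of the four copies, so $\Delta_o=0$. Lemma \ref{pot} gives $|\Delta_1|\le\hh a$.

Put $U(x,y)=V(x\vee y)+V(x\wedge y)-V(x)-V(y)$, so that $|U(x,y)|\le4\hh q$. Add the four martingales of Lemma \ref{corr} with the corresponding signs, stop at $\theta$, and use \eqref{aa}. This gives
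\[
[\ell(N+q)+\ell(N-q)-2\ell(N)]\,\E\theta\le\E U(X^x(\theta),X^y(\theta))-U(x,y)+5\hh\,\E a .
\]
By \eqref{scal}, the bracket is at least $2\ell(N)q^2/N^2$.

Repeat the construction from $(X^x(\theta),X^y(\theta))$, and so on. The restart times tend to infinity by (S3). The right sides telescope and $q(\cdot)$ is nonincreasing, so $2\ell(N)N^{-2}\,\E\int_0^\infty q(t)^2dt\le13\hh q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose first that $q(0)\le N/2$. Put $m(t)=\E q(t)$, $I(t)=\int_t^\infty m^2$ and $M=7N\TT$. Lemma \ref{inter} and the Markov property give $I\le Mm$. Hence $-I'\ge I^2/M^2$, and $I(t)\le M^2/t$. Since $t\,m(2t)^2\le I(t)$, we get $m(t)\le2M/t$. A general pair is handled by inserting its midpoint. This proves the first bound. Taking $y$ with law $\nu$ gives $t_{rel}\le224\TT$.

For the lower bound take $i,j,g$ as in Lemma \ref{pot}. Then $g\cdot X=g\cdot x+g\cdot W+L_i-L_j$. For $t\le\TT/64$ and any $k$, minimality, \eqref{scal} and \eqref{Llip} give
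\[
\E L_k(t;x)\le\E L_k(t;x/8)\le8\ell(N)t+N\hh/8\le N\hh/4 .
\]
Therefore $\E\, g\cdot X(t;Ne_i)-\E\, g\cdot X(t;Ne_j)\ge N\hh/2$. The map $x\mapsto g\cdot x$ is $\hh/2$-Lipschitz on $S_N$, so these two laws are at $W_1$-distance at least $N$. One of them is at distance at least $N/2$ from $\nu$.
\end{proof}

\section{Passage times on the cylinder}\label{sec:lpp}

The rest of the paper concerns \eqref{cyc}. By Brownian scaling we take $N=d$. Constants $c,C$ depend only on $\kappa$ unless stated otherwise. ``With high probability'' means with probability tending to one as $d\to\infty$, uniformly in the $\sigma_k$.

Take the $\beta_k$ two-sided, and extend them $d$-periodically to $k\in\Z$. We call elements of $\Z$ \emph{levels} and elements of $\Z_d$ \emph{sites}. A path from $(j,s)$ to $(k,t)$, with $j\le k$, is given by times $s=t_{j-1}\le t_j\le\dots\le t_k=t$. It is at level $i$ during $[t_{i-1},t_i]$. Its \emph{length} is its number of steps $k-j$, and its \emph{weight} is $\sum_i(\beta_i(t_i)-\beta_i(t_{i-1}))$. Let $\Lambda(j,s;k,t)$ be the maximal weight, and call the maximizers \emph{optimal}.

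For sites $j,k$ and $\rho>0$, let $K^\rho(j,s;k,t)$ be the maximum of $\text{weight}-\rho\cdot\text{length}$ over paths joining these points of the cylinder $\Z_d\times\R$. The maximizers are \emph{$\rho$-geodesics}. We omit $\rho$ when $\rho=1$. A $\rho$-geodesic never makes $d$ steps at one instant. The reflection $(k,t)\mapsto(-k,-t)$ gives a model of the same form, so each statement below has a time-reversed version.

Write $X_k=1+H_k-H_{k-1}$, where $H_k(t)=H_k(0)+\beta_k(t)+L_k(t)$. Minimality of $L$ gives
\begin{equation}\label{var}
H_k(t)=\max_{j\in\Z_d}\,[H_j(s)+K(j,s;k,t)],\qquad s\le t .
\end{equation}
We call any function satisfying \eqref{var} a \emph{solution}. For example, $K(j,s;\cdot,\cdot)$ is the solution that starts with all the mass at station $j$. Define
\[
\DD(s,t)=\max_{a,a',b,b'}\big[K(a,s;b,t)+K(a',s;b',t)-K(a,s;b',t)-K(a',s;b,t)\big].
\]
By \eqref{var}, any two solutions started at or before time $s$ satisfy
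\begin{equation}\label{oscD}
\osc\{H_k(r)-H'_k(r):k\in\Z_d,\ r\ge t\}\le\DD(s,t).
\end{equation}
In particular, enlarging $[s,t]$ can only decrease $\DD(s,t)$, and $\DD(0,t)=0$ implies $\tau_c\le t$. If every two geodesics over $[s,t]$ meet, exchanging their final parts shows that $\DD(s,t)=0$.

Suppose that on $[0,1]$ the path $\beta_0(t)$ stays within $1/2$ of $8dt$, and the other $\beta_k$ stay within $1/2$ of zero. Then every geodesic over $[0,1]$ spends more than half of its time at site $0$. Hence
\begin{equation}\label{crude}
\PP(\DD(0,1)=0)\ge c(d,\kappa)>0 .
\end{equation}
So the increments of $K(0,-T;\cdot,\cdot)$ stabilize as $T\to\infty$. They define a solution $H^*$ for all times, up to an additive constant, whose queue length process is stationary. The geodesics from $(0,-T)$ to a fixed point $p$ stabilize to a semi-infinite geodesic $\Gamma_p$, and any two of these coincide in the far past. Let $\hat H^*$ be the time-reversed counterpart of $H^*$, so that $\hat H^*_j(s)=\max_k[K(j,s;k,t)+\hat H_k^*(t)]$.

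Put $v=\E[H^*_k(1)-H_k^*(0)]$. By the ergodic theorem and scaling, $K^\rho(j,0;k,t)/t\to v/\rho$ almost surely. In particular, $v$ does not depend on $k$ and is unchanged by time reversal. Convexity in $\rho$ gives
\begin{equation}\label{len}
t^{-1}\cdot(\text{length of a $\rho$-geodesic over }[0,t])\to v/\rho^2\quad\text{a.s.}
\end{equation}

Let $g(j,k)=\E\Lambda(j,0;k,1)$. Scaling and Gaussian concentration give
\begin{equation}\label{conc}
\PP\big(|\Lambda(j,0;k,t)-g(j,k)\sqrt t|>y\big)\le2e^{-y^2/(2\kappa t)} .
\end{equation}
We also have, for $i\le j\le k$,
\begin{equation}\label{g}
g(i,k)^2\ge g(i,j)^2+g(j,k)^2,\qquad k-j\le g(j,k)^2\le C(k-j).
\end{equation}
The first inequality follows by concatenating paths at the best deterministic time. Together with $g(j,j+1)\ge1$, it gives the lower bound. The upper bound is the Sudakov--Fernique comparison with independent levels of variance $\kappa$. There the passage time is $\sqrt\kappa$ times the top eigenvalue of a GUE matrix of size $k-j+1$ \cite{Ba}. Optimizing over the length in \eqref{conc} and \eqref{g} gives $1/4\le v\le C$.

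\begin{lemma}\label{decay}
For $0<y<d$ and $t>0$, $\ \PP(\DD(0,t)>y)\le16d^2/(yt)$.
\end{lemma}
\begin{proof}
Put $\epsilon=y/(2d)$. Suppose that $\DD(s,t)>y$, and let $\gamma:a\to b$ and $\gamma':a'\to b'$ be geodesics for a maximizing quadruple. They are disjoint, so we can lift them to the plane with $\gamma<\gamma'<\gamma+d$.

Suppose that a $(1-\epsilon)$-geodesic $\zeta$ over $[s,t]$ is longer than $\gamma$ by $3d$ or more. A suitable lift of $\zeta$ then meets $\gamma$, $\gamma'$ and $\gamma+2d$, in this order, at points $p_1,p_2,p_3$. On the cylinder, $\zeta$ and $\gamma$ both join $p_1$ to $p_3$, and $\zeta$ uses $2d$ more steps. Since $\zeta$ is a $(1-\epsilon)$-geodesic, its weight minus length on this stretch is at least that of $\gamma$ minus $2\epsilon d=y$. Now form two paths. The first follows $\gamma$ to $p_1$, then $\zeta$ to $p_2$, then $\gamma'$. The second follows $\gamma'$ to $p_2$, then $\zeta$ to $p_3$, then $\gamma$. They join $a$ to $b'$ and $a'$ to $b$, and they show that $\DD(s,t)\le y$. This is a contradiction.

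In the same way, no $(1+\epsilon)$-geodesic is shorter than $\gamma$ by $3d$ or more. Thus, when $\DD(s,t)>y$, a $(1-\epsilon)$-geodesic over $[s,t]$ is longer than a $(1+\epsilon)$-geodesic by at most $6d$.

Let $\tau_0=0$ and $\tau_{n+1}=\inf\{t>\tau_n:\DD(\tau_n,t)\le y\}$. The increments are i.i.d., and they are positive because $\DD(s,s)=d$. On each $[\tau_n,\tau_{n+1}]$ the difference of lengths is at most $8d$, allowing for steps at the endpoints. By \eqref{len} and the law of large numbers,
\[
\epsilon\le v[(1-\epsilon)^{-2}-(1+\epsilon)^{-2}]\le8d/\E\tau_1 .
\]
Markov's inequality for $\tau_1$ finishes the proof.
\end{proof}

From now on $d\ge3$.

\begin{lemma}\label{generic}
Almost surely, no optimal path makes two steps at the same interior time, and there is no interior time at which one optimal path enters a site while another leaves it. For a fixed time, almost surely no optimal path of positive duration steps at that time. For fixed endpoints, the maximizers in $\Lambda$ and $K$ are almost surely unique.
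\end{lemma}
\begin{proof}
A single step from $k$ to $k+1$ occurs at a local maximum of $\beta_k-\beta_{k+1}$. A multiple step from $a$ to $b\ge a+2$ occurs at a left-sided local maximum of both $\beta_a-\beta_{a+1}$ and $\beta_a-\beta_{a+2}$, and at a right-sided local maximum of both $\beta_{b-1}-\beta_b$ and $\beta_{b-2}-\beta_b$.

So in either excluded situation, on each side of the time in question, a nondegenerate planar Brownian motion stays for a while in a wedge of angle less than $\pi$, with vertex at its position at that time. By Spitzer's estimate \cite{Sp}, staying in such a wedge for a fixed time from distance $\eta^{1/2-o(1)}$ of the vertex has probability $O(\eta^{1/2+\alpha})$, for some $\alpha>0$. Cover a bounded time interval by $O(1/\eta)$ intervals of length $\eta$. L\'evy's modulus of continuity, independence of the two sides and a union bound show that no such time exists.

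A fixed time is almost surely not a one-sided local maximum. Finally, a continuous Gaussian process on a compact metric space with nondegenerate increments has an almost surely unique maximizer \cite[Lemma 2.6]{KP}. Apply this to the occupation functions on the cylinder of paths of bounded length. By the preceding assertions, the occupation function determines an optimal path.
\end{proof}

By exchanging pieces, a geodesic that meets a unique geodesic twice follows it in between. The same holds in the plane for optimal paths. We use this repeatedly to order paths.

\section{An integration by parts formula}\label{sec:ibp}

For a path $\gamma$, let $u_k(t)$ be the indicator that it is at site $k$ at time $t$. Set $u_k=0$ outside the time span of the path. For two paths define
\begin{equation}\label{om}
\omega(\gamma,\gamma')=\frac12\sum_k\sigma_k^2\int(u_k'\,du_k-u_k\,du_k')
=\frac12\sum_k\sigma_k^2\sum_{a,b}\Delta u_k(a)\,\Delta u'_k(b)\operatorname{sgn}(a-b).
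\end{equation}
Here $u'$ belongs to $\gamma'$, integrands take their midpoint value at jumps, and $\Delta$ denotes a jump. An \emph{overlap} is a maximal time interval on which the two paths agree on the cylinder. For paths as in Lemma \ref{generic} with distinct endpoint times, only the ends of overlaps contribute to \eqref{om}:
\begin{itemize}
\item the start of an overlap, at site $k$, gives $+\sigma_k^2/2$ if $\gamma$ is the path that arrives, and $-\sigma_k^2/2$ if it is $\gamma'$;
\item the end of an overlap, at site $k$, gives $+\sigma_k^2/2$ if $\gamma'$ is the path that leaves, and $-\sigma_k^2/2$ if it is $\gamma$.
\end{itemize}
Starting counts as arriving, and terminating counts as leaving. Two geodesics with fixed endpoints have at most one overlap, so $|\omega|\le\kappa$ for them, however long the overlap is.

\begin{lemma}\label{ibp}
(a) For $i=1,2$ let $G_i=\max_{p\in A_i}[K(q_i;p)+c_p]$, where $q_i$ is a point, $A_i$ is a set of points at one later time, and the $c_p$ are constants. Let $\gamma_i$ be the maximizing geodesic. Let $G^r=K(j,s+r;k,t+r)$, with geodesic $\gamma^r$. For $\varphi\in C^1$ with bounded derivative,
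\[
\E[\varphi(G_1-G_2)(G^b-G^a)]=\int_a^b\E\big[\varphi'(G_1-G_2)\big(\omega(\gamma_1,\gamma^r)-\omega(\gamma_2,\gamma^r)\big)\big]dr .
\]
(b) Fix $n$ and write $\Lambda(t)=\Lambda(0,0;n,t)$. Let $\mathcal N(t_1,t_2)$ be the number of overlaps of the optimal paths for $\Lambda(t_1)$ and $\Lambda(t_2)$. For $0<t<t'$,
\[
\E\Big(\frac{\Lambda(t')}{\sqrt{t'}}-\frac{\Lambda(t)}{\sqrt t}\Big)^2\le2\kappa\log(t'/t)\sup_{t\le t_1<t_2\le t'}\E\mathcal N(t_1,t_2).
\]
\end{lemma}
\begin{proof}
Let $F,G$ be functionals of a white noise on $\Z_d\times\R$ with square integrable Malliavin derivatives. Suppose that the time derivative $\partial_tDG$ is also square integrable. Let $G^r$ be the translate of $G$ by time $r$, and let $f_n,g_n$ be the symmetric chaos kernels of $F,G$. Then
\begin{equation}\label{chaos}
\frac d{dr}\E[FG^r]=-\sum_nn\cdot n!\,\langle f_n,\partial_1g_n(\cdot-r)\rangle=-\E\langle DF,\partial_tDG^r\rangle .
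\end{equation}

For (a), first restrict all maxima to paths of bounded length. Replace each $\beta_k$ by its convolution with a centered Gaussian kernel $\psi_\eta$ of width $\eta$. Along a sequence $\eta\to0$, the maximizing occupation functions are again almost surely unique. A smoothed passage time has Malliavin derivative $(\sigma_k\psi_\eta*u_k)_k$, where $u$ is its maximizer, so \eqref{chaos} applies. It gives the asserted identity for the smoothed model, with $\frac12\operatorname{sgn}$ in \eqref{om} replaced by the odd antiderivative of $\psi_\eta*\psi_\eta$.

As $\eta\to0$, the passage times converge in $L^2$, and the step times of the maximizers converge by uniqueness. The smoothed sums \eqref{om} are bounded in terms of the lengths. Each of their terms converges to the right limit, except possibly when its two jump times have the same limit. For all but finitely many $r$, Lemma \ref{generic} shows that this happens only at a step made jointly inside an overlap. For small $\eta$, the two smoothed maximizers then meet shortly before and shortly after that step. By uniqueness they make the step simultaneously, so the term is zero, as it is in the limit. Dominated convergence proves (a) for bounded lengths. The length of an unrestricted geodesic is integrable by \eqref{conc} and \eqref{g}, and it bounds the length of the restricted maximizer. So the restriction can be removed.

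For (b), write $dB_k(e^\theta)=e^{\theta/2}d\tilde B_k(\theta)$, where $d\tilde B$ is a white noise. The variables $G^r=e^{-r/2}\Lambda(e^r)$ are translates of one functional of $d\tilde B$. Their derivatives are $\sigma_ke^{(\theta-r)/2}u_k(e^\theta)$. The proof of (a) applies to these functions, with $F=G^b-G^a$. In the first expression in \eqref{om}, the derivatives of the exponential factors cancel. For the pair $G^r,G^{r'}$, a contribution at logarithmic time $\theta$ is multiplied by $e^{\theta-(r+r')/2}\le1$. So each overlap contributes at most $\kappa$ in absolute value. Take $a=\log t$ and $b=\log t'$.
\end{proof}

We now pass to stationarity. The geodesics $\Gamma_p$ and $\Gamma_q$ have one overlap, which is half-infinite. Let $\omega^*(p,q)$ be the contribution of its end to $\omega(\Gamma_p,\Gamma_q)$. Put
\[
Y_k(a,b)=H_k^*(b)-H_k^*(a)-v(b-a).
\]
If $G_i=\max_{p\in A_i}[H^*(p)+c_p]$ is attained at $p_i$, then
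\begin{equation}\label{stat}
\E[\varphi(G_1-G_2)Y_k(a,b)]=\E\Big[\varphi'(G_1-G_2)\int_a^b\big(\omega^*(p_1,(k,r))-\omega^*(p_2,(k,r))\big)dr\Big].
\end{equation}
To see this, apply Lemma \ref{ibp}(a) with $q_1=q_2=(0,-T)$ and $G^r=K(0,r-T;k,r)$, and let $T\to\infty$ with $d$ fixed. By \eqref{crude}, the following holds with probability tending to one. The three geodesics share a stretch in the middle, so the starts of the two overlaps give equal terms, which cancel. The variable $G_1-G_2$ equals its stationary version, and it also equals a function of the noise after time $-T/2$. The variable $G^b-G^a-Y_k(a,b)$, which is centered, equals a function of the noise before time $-T/2$. All these variables are bounded in every $L^p$, uniformly in $T$, and \eqref{stat} follows.

The sign of $\omega^*$ has a simple description. Lift the geodesics $\Gamma_p$ to the plane so that they agree in the far past. At any common time two of these lifts are less than $d$ apart, since otherwise they would meet a second time on the cylinder. Thus, at a given time, the sites $i$ receive lifts $\hat\imath$ that fill $d$ consecutive levels. For distinct sites at that time,
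\begin{equation}\label{tree}
\omega^*(i,j)=\tfrac12\operatorname{sgn}(\hat\jmath-\hat\imath)\,s_{ij},
\end{equation}
where $s_{ij}\in[1,\kappa]$ is the variance at the site where the two geodesics separate. If $\hat\imath<\hat\jmath<\hat k$, planarity gives $s_{ik}\in\{s_{ij},s_{jk}\}$.

\begin{lemma}\label{incr}
Let $Y=Y_k(0,s)$. For all $s,y>0$, $\ \PP(|Y|>y)\le2e^{-y^2/(2\kappa s)}$. There is $c>0$ such that, if $s\le cd$, then $\PP(|Y-z|\ge\sqrt s/2)\ge c$ for every $z\in\R$.
\end{lemma}
\begin{proof}
By \eqref{stat}, $\E[\varphi(Y)Y]=\E[\varphi'(Y)\tau]$, where
\[
\tau=\int_0^s\big(\omega^*((k,s),(k,r))-\omega^*((k,0),(k,r))\big)dr,\qquad|\tau|\le\kappa s .
\]
Hence $\E Y^{2n}\le(2n-1)\kappa s\,\E Y^{2n-2}$. This gives $\E\cosh(\lambda Y)\le e^{\lambda^2\kappa s/2}$, and the tail bound follows.

Let $k+dw(r)$ be the level at which the lift of $\Gamma_{(k,r)}$ ends. The integer-valued process $w$ is nondecreasing and has stationary increments. By \eqref{len}, $\E[w(s)-w(0)]=vs/d$. If $w(s)=w(0)$, then of two of these geodesics the one that terminates earlier lies above the other, and it leaves the overlap first. In that case $\tau\ge s$. Therefore $\E Y^2=\E\tau\ge s(1-2\kappa vs/d)\ge s/2$ for $s\le cd$. The Paley--Zygmund inequality for $(Y-z)^2$ gives the second assertion.
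\end{proof}

\section{Peaks and pinch points}\label{sec:peak}

\begin{lemma}\label{speed}
There are $c_1>0$ and $C_1\ge2$ with the following property. Fix $\delta>0$ and let $\delta d\le m\le d$. With high probability, for all sites $k$:
\begin{itemize}
\item[(i)] $\Gamma_{(k,0)}$ makes fewer than $m$ steps in $[-c_1m,0]$;
\item[(ii)] $\Gamma_{(k,0)}$ makes more than $m$ steps in $[-C_1m,0]$, and so does every geodesic that ends at $(k,0)$ and starts at a time $s<-C_1m$ with $\DD(s,-C_1m)\le\sqrt d$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma \ref{incr}, \eqref{conc} and a union bound over $k$, all the increments and passage times below are within $o(d)$ of their means with high probability.

Put $j=k-m$ and $u=c_1m$. Suppose that $\Gamma_{(k,0)}$ visits $(j,-r)$ with $r\le u$. Since $H_j^*-\beta_j$ is nondecreasing,
\begin{align*}
H_j^*(-4u)+\Lambda(j,-4u;k,0)&\le H_j^*(-r)+\Lambda(j,-r;k,0)\\
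&\le H_j^*(0)+\Lambda(j,-u;k,0)-\beta_j(0)+\beta_j(-u).
\end{align*}
By \eqref{g} this gives $\sqrt{mu}\le4vu+o(d)$, which is false if $c_1$ is small.

Now put $u=C_1m$. Let $H$ be $H^*$, or the solution issued from the starting point of the geodesic in (ii). Suppose that the geodesic is at a level $i\in[j,k]$ at time $-u$. Since $H_i-(k-i)\le H_k$, we have $H_k(0)-H_k(-u)\le\Lambda(j,-u;k,0)$. By \eqref{oscD} this gives $u/4\le C\sqrt{mu}+o(d)$, which is false if $C_1$ is large.
\end{proof}

For $f:\Z_d\to\R$, a site $k$ and $m\le d/8$, define the \emph{margin}
\[
\mathsf M_{k,m}(f)=f_k-\max\{f_a:\operatorname{dist}(a,k)\ge2m\}.
\]

\begin{lemma}\label{gap}
For each $\varepsilon>0$ there is $A$ such that, for all large $d$ and all $k,m$,
\[
\PP\big(\mathsf M_{k,m}(H^*(0)+\hat H^*(0))<-A\sqrt d\big)\le\varepsilon .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{speed}(ii), with high probability every $\Gamma_{(a,0)}$ visits site $k$ at some time $-r\in[-C_1d,0]$. Then
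\[
H_a^*(0)+\hat H_a^*(0)=H_k^*(-r)+K(k,-r;a,0)+\hat H_a^*(0)\le H_k^*(-r)+\hat H_k^*(-r).
\]
As a function of $r$, the right side has centered increments, because the drifts $\mp v$ cancel. These increments are sub-Gaussian by Lemma \ref{incr} and its reversed version. Dudley's bound shows that the expected oscillation over $[0,C_1d]$ is at most $C\sqrt d$.
\end{proof}

The next lemma is the key step. Although the law of $H^*(0)$ is unknown, it has a high peak at a prescribed place with probability bounded below.

\begin{lemma}\label{peak}
For $\delta,A>0$ there are $p>0$ and $d_0$, depending only on $\delta,A,\kappa$, with the following property. Let $d\ge d_0$ and $\delta d\le m\le d/8$, let $f$ be deterministic, and put $F=\mathsf M_{k,m}(H^*(0)+f)$. If $\PP(F\ge-A\sqrt d)\ge1/2$, then $\PP(F\ge A\sqrt d)\ge p$.
\end{lemma}
\begin{proof}
Relabel the sites so that $k=0$, and let $a$ be the maximizing site in the margin. Put $u=c_1m$ and $Z=Y_m(-u,0)-Y_{-m}(-u,0)$. By \eqref{stat},
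\[
\E[\varphi(F)Z]=\E[\varphi'(F)\tau],
\]
where $\tau$ is an integral over $r\in[-u,0]$ and $|\tau|\le2\kappa u$.

Consider the event in Lemma \ref{speed}(i), whose complement has probability $\varepsilon_d\to0$. On it, the four sites
\[
z_1=\Gamma_{(0,0)}(r),\qquad z_2=m,\qquad z_3=\Gamma_{(a,0)}(r),\qquad z_4=-m
\]
are distinct and in cyclic order. With all points taken at time $r$, the integrand of $\tau$ equals
\[
\omega^*(z_1,z_2)+\omega^*(z_2,z_3)+\omega^*(z_3,z_4)+\omega^*(z_4,z_1).
\]
This sum is invariant under cyclic relabelling, so we may assume that the lifts are increasing. By \eqref{tree}, it equals $\frac12(s_{z_1z_2}+s_{z_2z_3}+s_{z_3z_4}-s_{z_1z_4})$. The last variance equals one of the first three, so the sum is at least $1$, whatever the value of $\kappa$. Thus $\tau\ge u$ on this event.

Let $p(y)=\PP(F\ge y)$, $y_1=A\sqrt d$ and $\Phi(x)=x\sqrt{\log(e/x)}$. The function $\Phi$ is increasing on $[0,1]$. Lemma \ref{incr} gives $\E[|Z|;F\ge y]\le C\sqrt u\,\Phi(p(y))$. By bounded approximation we may take $\varphi(x)=\int_{-\infty}^x\one_{[y,y_1)}$ for $y<y_1$. This yields
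\[
p(y)\le q(y):=p(y_1)+C\varepsilon_d+\frac C{\sqrt u}\int_y^{y_1}\Phi(p(z))\,dz .
\]
Hence $-q'\le Cu^{-1/2}\Phi(q)$ as long as $q\le1$. Since $q(-y_1)\ge1/2$, either $q(y_1)\ge1/2$ or
\[
\int_{q(y_1)}^{1/2}\frac{dx}{\Phi(x)}\le\frac{2Cy_1}{\sqrt u}\le\frac{CA}{\sqrt\delta}.
\]
The integral of $1/\Phi$ diverges at zero. So $q(y_1)$ is bounded below, and the same holds for $p(y_1)$ once $d$ is large.
\end{proof}

\begin{lemma}\label{pinch}
There are $c_0,A_0>0$ with the following property. For all large $d$ and all $t_0\ge A_0d^{3/2}$, there are $t\in[t_0,2t_0]$ and $s\in[c_0d,d]$ such that, with probability at least $c_0$, all geodesics from $\{0\}\times[0,s]$ to $\{0\}\times[t,t+s]$ pass through one point.
\end{lemma}
\begin{proof}
Let $S=\delta d$, where $\delta$ is a small constant chosen below. Let $G^r=K(0,r;0,t+r)$, with geodesic $\gamma^r$.

\emph{Step 1: a lower bound on the variance.} Write $G^S-G^0=Q_1-Q_2$, where
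\[
Q_1=K(0,S;0,t+S)-K(0,S;0,t),\qquad Q_2=K(0,0;0,t)-K(0,S;0,t).
\]
By \eqref{oscD}, both $Q_1$ and $H_0^*(t+S)-H_0^*(t)$ are within $\DD(t/2,t)$ of the corresponding increment of $K(0,t/2;0,\cdot)$. That increment depends only on the noise after time $t/2$. Likewise, $Q_2$ is within $\DD(S,t/2)$ of a function of the noise before time $t/2$. Lemmas \ref{decay} and \ref{incr} now give
\[
\E(G^S-G^0)^2\ge c_2S\qquad\text{for }t\ge A_0(\delta)d^{3/2},
\]
where $c_2>0$ does not depend on $\delta$.

\emph{Step 2: equal windings.} Let $w(a,b)$ be the length, divided by $d$, of a geodesic from $(0,a)$ to $(0,b)$. It does not decrease when $[a,b]$ is enlarged, provided one of the two geodesics is unique. Otherwise the two geodesics would meet twice with different numbers of steps in between.

Let $\mathcal W$ be the event that all geodesics from $\{0\}\times[0,S]$ to $\{0\}\times[t,t+S]$ have the same winding $w$. With $\bar w(t)=\E w(0,t)$, we get $\PP(\mathcal W^c)\le\bar w(t+S)-\bar w(t-S)$. The length of a geodesic is at most $2(K^{1/2}-K^1)$, so $\bar w(t)\le Ct/d$ for $t\ge d$. Averaging over $t\in[t_0,2t_0]$, we find $t$ with $\PP(\mathcal W^c)\le C\delta$. Fix $\delta$ so that this is at most $c_2/(4\kappa)$.

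\emph{Step 3: touching.} Lift $\gamma^0$ and $\gamma^r$ to start at level $0$. Let $E_r$ be the event that $\mathcal W$ holds and these lifts meet. We claim that $\omega(\gamma^r,\gamma^0)\le0$ on $\mathcal W\setminus E_r$.

On that event $\gamma^r$ lies below $\gamma^0$, so an overlap must be a meeting of $\gamma^0$ with $\gamma^r+jd$ for some $j\ge1$. On $\mathcal W$, the path $\gamma^0$ does not reach level $d$ by time $S$, and $\gamma^r$ leaves level $(w-1)d$ before time $t$. So $\gamma^r+jd$ lies above $\gamma^0$ both before and after the single overlap. Thus $\gamma^0$ arrives and $\gamma^r$ leaves, and both contributions are negative. This proves the claim.

Lemma \ref{ibp}(a) and translation invariance now give
\[
c_2S\le\E(G^S-G^0)^2=2\int_0^S\E\,\omega(\gamma^r,\gamma^0)\,dr\le\frac{c_2S}2+2\kappa\int_0^S\PP(E_r)\,dr .
\]
Hence some $s\in[c_2S/(8\kappa),S]$ has $\PP(E_s)\ge c_2/(8\kappa)$. On $E_s$, every geodesic between the two segments in the statement lies between $\gamma^s$ and $\gamma^0$. It therefore passes through their common points.
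\end{proof}

\section{Mixing time of the cyclic network}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm2}: upper bound]
It suffices to show that
\begin{equation}\label{goal}
\PP(\DD(0,Cd^{3/2})=0)\ge c .
\end{equation}
Independence over disjoint time intervals then gives the tail bound for $\tau_c$, and the coupling inequality gives the rest. By \eqref{crude}, we may assume that $d$ is large.

Take $t,s$ from Lemma \ref{pinch} with $t_0=A_1d^{3/2}$. By Lemma \ref{decay}, we can fix $A_1\ge A_0$ so that $\PP(\DD(s,t)>\sqrt d)\le c_0/32$. Put $t'=t+s$ and $m=\lfloor s/(4C_1)\rfloor$, so that $cd\le m\le d/8$. Let $\mathcal G$ be the $\sigma$-field of the noise in $[0,t']$, and define
\[
F_-=\mathsf M_{-2m,m}\big(H^*(0)+K(\cdot,0;0,t')\big),\qquad
F_+=\mathsf M_{2m,m}\big(K(0,0;\cdot,t')+\hat H^*(t')\big).
\]
Let $\mathcal M\in\mathcal G$ be the event on which the following hold.
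\begin{itemize}
\item[(M1)] All geodesics from $\{0\}\times[0,s]$ to $\{0\}\times[t,t']$ pass through one point.
\item[(M2)] $\DD(s,t)\le\sqrt d$, and every geodesic over $[0,t']$ makes more than $4m$ steps in each of $[0,s]$ and $[t,t']$.
\item[(M3)] $\PP(F_\pm\ge-A\sqrt d\mid\mathcal G)\ge1/2$ for both signs.
\end{itemize}
Condition (M1) has probability at least $c_0$. By Lemma \ref{speed}(ii) and its reversed version, (M2) fails with probability at most $c_0/4$. The difference $K(\cdot,0;0,t')-\hat H^*(0)$ has oscillation at most $\DD(s,t)$, and so does $K(0,0;\cdot,t')-H^*(t')$. By Lemma \ref{gap}, we can therefore fix $A\ge3$ with $\PP(F_\pm<-A\sqrt d)\le c_0/16$. By Markov's inequality, (M3) fails with probability at most $c_0/4$. Thus $\PP(\mathcal M)\ge c_0/2$.

Given $\mathcal G$, the variable $F_-$ depends only on the noise before time $0$, and $F_+$ only on the noise after time $t'$. On $\mathcal M$, Lemma \ref{peak} and its reversed version give $\PP(F_\pm\ge3\sqrt d\mid\mathcal G)\ge p$. Now use Lemma \ref{decay} to choose $T=A_2d^{3/2}$ with $\PP(\DD(-T,0)>\sqrt d)\le p/2$. By conditional independence, with probability at least $c_0p^2/8$ the event $\mathcal M$ holds together with
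\[
F_\pm\ge3\sqrt d,\qquad\DD(-T,0)\le\sqrt d,\qquad\DD(t',t'+T)\le\sqrt d .
\]

On this event, take a geodesic from any $(a,-T)$ to any $(b,t'+T)$. Its site at time $0$ maximizes $K(a,-T;\cdot,0)+K(\cdot,0;b,t'+T)$. By \eqref{oscD} and its reversed version, this function differs from the one defining $F_-$ by a function of oscillation at most $2\sqrt d$. So the site lies in $(-4m,0)$. In the same way, the site at time $t'$ lies in $(0,4m)$. By (M2), the geodesic visits site $0$ during $[0,s]$ and during $[t,t']$. By (M1), it passes through the common point. Hence $\DD(-T,t'+T)=0$, which proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}: lower bound]
Start with all the mass at station $0$. Put $\Lambda_j(t)=\Lambda(0,0;jd,t)$ and $g_j=g(0,jd)$. Then $H_0(t)=\max_j[\Lambda_j(t)-jd]$.

Fix a small $\theta>0$, put $w=\lfloor\theta\sqrt d\rfloor$, and define $t$ by
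\[
4v\sqrt t=g_w+g_{w+1}.
\]
By \eqref{g}, $c\theta d^{3/2}\le t\le C\theta d^{3/2}$ for large $d$. With this choice, the stationary growth rate $v$ lies midway between the mean growth rates of $\Lambda_w$ and $\Lambda_{w+1}$ at time $t$. Let $s=\delta d$, where $\delta$ is small and depends only on $\kappa$, and set
\[
U_-=\Lambda_w(t+s)-\Lambda_w(t),\qquad U_+=\Lambda_{w+1}(t+2s)-\Lambda_{w+1}(t+s).
\]

\emph{Means.} By \eqref{g}, $g_j^2-g_{j-1}^2\ge d$. So $\lambda:=(g_{w+1}-g_w)/(g_{w+1}+g_w)\ge c/w$. Since $\E\Lambda_j(t)=g_j\sqrt t$, we have $\E U_-\le vs(1-\lambda)$ and $\E U_+\ge vs(1+\lambda)(1-s/t)$. Also $s/t\le C\delta/w$. For small $\delta$ this gives
\[
\E U_-\le vs-2\Delta,\qquad\E U_+\ge vs+2\Delta,\qquad\text{where }\Delta=cs/w .
\]

\emph{Variances.} Let $j\in\{w,w+1\}$ and $t\le t_1<t_2\le t+2s$. Let $\gamma,\gamma'$ be the optimal paths for $\Lambda_j(t_1),\Lambda_j(t_2)$, so that $\gamma'\le\gamma$. For each $i$, the path $\gamma$ shares at most one interval with $\gamma'+id$. Hence $\mathcal N(t_1,t_2)\le j+1$.

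If $\gamma'$ has reached level $(j-1)d$ by time $t_1$, then $\gamma\le\gamma'+d$, and $\mathcal N(t_1,t_2)\le2$. Otherwise $\gamma'$ visits that level during $[t_1,t_2]$, and then
\[
\Lambda_j(t_2)-\Lambda_{j-1}(t_2)\le\Lambda(0,t_1;d,t_2)-\beta_0(t_2)+\beta_0(t_1).
\]
The left side has mean at least $cd$, and the right side has mean at most $C\sqrt\delta\,d$. For small $\delta$, \eqref{conc} bounds the probability of this inequality by $Ce^{-cd^2/t}\le Ce^{-c\sqrt d}$. So $\E\mathcal N(t_1,t_2)\le3$ for large $d$. Lemma \ref{ibp}(b), together with $\operatorname{Var}(\Lambda_j(t)/\sqrt t)\le\kappa$, now gives $\operatorname{Var}U_\pm\le Cs$.

\emph{A distinguishing event.} By periodicity, $\Lambda_j(r)=\Lambda(-jd,0;0,r)$. Exchanging pieces of crossing paths therefore shows that the increments of $\Lambda_j(\cdot)$ are nondecreasing in $j$. Let $j^*$ attain the maximum defining $H_0(t+s)$. If $j^*\le w$, then $H_0(t+s)-H_0(t)\le U_-$. If $j^*\ge w+1$, then $H_0(t+2s)-H_0(t+s)\ge U_+$. By Chebyshev's inequality, the event
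\[
\{H_0(t+s)-H_0(t)\le vs-\Delta\}\cup\{H_0(t+2s)-H_0(t+s)\ge vs+\Delta\}
\]
has probability at least $1-Cs/\Delta^2\ge1-C\theta^2$. For the stationary process its probability is at most $C\theta^2$, by Lemma \ref{incr}.

This event is determined by $X(t)$ and the independent noise after time $t$. Hence $\|\mathcal L(X(t))-\nu\|_{TV}\ge1-C\theta^2$. The distance to stationarity is nonincreasing in time. Choosing $\theta$ with $1-C\theta^2>\varepsilon$ gives $t_{mix}(\varepsilon)\ge c\theta d^{3/2}$. For general $N$, Brownian scaling multiplies all times by $(N/d)^2$.
\end{proof}

\end{document}
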